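# A nonlinear index for positive scalar curvature in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** In high dimensions, spaces of positive scalar curvature (psc) metrics are studied through the Dirac index. We show that this index vanishes identically for $S^4$. We replace it by a $KO$-valued invariant of the Seiberg–Witten equations, whose image is exactly the torsion of $KO_*$. Every component of the space of psc metrics on $S^4$ has $\pi_k\ne0$ for all $k\geq 8$ with $k\equiv0,1,2,7\pmod 8$. The space has at least four components, and the mapping class group of $S^4$ surjects onto the dihedral group of order eight. The spaces of psc metrics on $\mathbb{CP}^2$ and $S^2\times S^2$ have infinitely many nonzero homotopy groups.

## 1. Introduction

Let $\mathcal R^+(M)$ be the space of psc metrics on $M$. Seeking to understand the topology of $\mathcal R^+(S^n)$, Walsh [W] showed that connected sum gives it, up to homotopy, an action of the little $n$-discs operad for $n\ge3$. He singled out $n=4$ as the case his argument could not reach.

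### Previous results

The space $\mathcal R^+(S^n)$ is contractible for $n=2$, and for $n=3$ by Bamler–Kleiner [BK]. In higher dimensions the main tool is Hitchin's index difference [H],
$$\pi_k\mathcal R^+(S^n)\to KO_{k+n+1}.$$
It is nonzero whenever its target is, by Botvinnik–Ebert–Randal-Williams [BERW] for $n\geq6$ and Perlmutter [Pe] for $n=5$. Crowley–Schick–Steimle [CSS] realised its torsion values by diffeomorphisms of $D^n$ for $n\ge6$.

In dimension four, Ruberman [R] and Auckly–Ruberman [AR] found large homotopy groups in finitely many degrees, on manifolds with large $b_2$. Gabai, Gay and Hartman have announced an exotic diffeomorphism of $S^4$ (see [KPT]).

The best result on $\mathcal R^+(S^4)$ is due to Kang, Park and Taniguchi [KPT]. They detect an exotic diffeomorphism with the $\mathbb Z/2$-valued invariant of Lin–Mukherjee [LM]. They deduce that $\mathcal R^+(S^4)$ is disconnected and that no component is simply connected. They also show that the round component has nonzero homotopy groups in infinitely many unspecified degrees.

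### New results

In Theorems A–C, $M$ is any closed connected spin 4-manifold with $b_2(M)=0$, and $g$ is any psc metric on it. A disc $D^4\subset M$ gives an orbit map $\mathrm{ev}\colon \mathrm{Diff}_\partial(D^4)\to\mathcal R^+(M)$. We construct a *nonlinear index*
$$\nu\colon\pi_k(\mathcal R^+(M),g)\to KO_{k+1},$$
which is a homomorphism for $k\ge1$.

**Theorem A.**

1. For every $k\equiv0,1\pmod 8$, the map $\nu\circ \mathrm{ev}_*\colon\pi_k\mathrm{Diff}_\partial(D^4)\to KO_{k+1}=\mathbb Z/2$ is split surjective. In all other degrees $\nu=0$.
2. The map $\mathrm{ev}_*$ is also nonzero for every $k\equiv2\pmod8$, and for every $k\equiv7\pmod 8$ with $k\ge15$.

These classes lie in the orbit of $g$. They are therefore also nonzero in the spaces of metrics of positive Ricci curvature and of positive sectional curvature on $S^4$.

**Theorem B.** The group $\pi_0\mathrm{Diff}(S^4)$ surjects onto the dihedral group of order eight, with $\pi_0\mathrm{Diff}^+(S^4)$ mapping onto $(\mathbb Z/2)^2$. In particular, some diffeomorphism of $S^4$ is not isotopic to its mirror image. The space $\mathcal R^+(M)$ has at least four components, and $\pi_{8k+1}(\mathcal R^+(M),g)$ has a $(\mathbb Z/2)^2$ summand for every $k\geq 0$.

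**Theorem C.** The index difference $\mathcal R^+(M)\to\Omega^{\infty+5}KO$ is null-homotopic on every finite complex. No exotic sphere with nonzero $\alpha$-invariant lies in the image of the Gromoll map $\pi_k\mathrm{Diff}_\partial(D^4)\to\Theta_{k+5}$.

So the theorems of [BERW] and [CSS] are false in dimension four.

**Theorem D.** Let $M$ be a connected sum of copies of $S^2\times S^2$, $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$ which is spin or has nonzero signature. Then a component of $\mathcal R^+(M)$ has infinitely many nonzero homotopy groups. In particular, $\mathcal R^+(\mathbb{CP}^2)$ and $\mathcal R^+(S^2\times S^2)$ are not contractible.

Walsh's candidate for the inverse of a metric under connected sum is its mirror image. Section 4 shows that this fails on $S^4$. We do not decide whether $\pi_0\mathcal R^+(S^4)$ is a group.

## 2. The invariant

### Finite-dimensional approximation

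Let a compact Lie group act on Hilbert bundles over a finite complex $B$, trivially on $B$. Let $F=l+c$ be an equivariant fibrewise map, with $l$ linear Fredholm and $c$ compact. Suppose $F$ has no zeros on the boundary of a bounded invariant region.

For a large trivial finite-rank subbundle $W$ of the target, put $V=l^{-1}W$. Then $l+\mathrm{pr}_Wc$ determines a fibrewise equivariant map $f\colon S^V\to S^W$ [BF]. Its stable class depends on the region only through the zeros enclosed. It is unchanged by homotopies with no zeros on the boundary, and it takes products to smash products. When the zero set is bounded, we enclose all of it.

We also use tom Dieck's character formula [tD]. Let $f\colon S^V\to S^W$ be an equivariant map of complex representation spheres with $\dim V^\gamma=\dim W^\gamma$. The character of its $K$-theory degree at $\gamma$ is
$$\deg(f^\gamma)\,\frac{\det(1-\gamma\mid W/W^\gamma)}{\det(1-\gamma\mid V/V^\gamma)}.\tag{1}$$

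### The monopole map

Let $G=\mathrm{Pin}(2)=S^1\cup jS^1\subset\mathbb H$, and let $\xi$ be its real sign representation. Let $E\to B$ be a bundle of closed connected 4-manifolds with $b_2=0$, with a fibrewise spin structure and metric. For a positive spinor $\Phi$, a real 1-form $a$ and $s\in\mathbb R$, put
$$F(\Phi,a,s)=\big(D\Phi+ia\cdot\Phi,\ \ d^+a-q(\Phi),\ \ d^*a-\langle dw,a\rangle+s\beta,\ \ \Pi a\big).$$

Here $w$ is any function, and $\beta\ge0$ is a function not identically zero on any fibre. The map $\Pi$ is linear and $L^2$-bounded, takes values in $H^1(\text{fibre};\mathbb R)$, and sends closed forms to their classes. These choices form a convex set. Taking $w=0$ and $\beta=1$ gives the usual gauge fixing.

We normalise the quadratic map $q$ by $\langle iq(\Phi)\cdot\Phi,\Phi\rangle=|\Phi|^4$, and regard $F$ as a map $L^2_4\to L^2_3$. It is $G$-equivariant, with $G$ acting through $\xi$ on everything except spinors. Its zero set is bounded, by Seiberg–Witten compactness.

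Write $F=l+c$ with $l=D\oplus l_0$. The operator $l_0$ has index zero and is invertible. Indeed, suppose $l_0(a,s)=0$. Integrating the gauge equation against $e^w$ gives $s=0$. The equations $d^+a=0$ and $\Pi a=0$ give $a=d\varphi$, and the maximum principle makes $\varphi$ constant.

Suppose the metric is psc over a subcomplex $A\subset B$. There $D$ is invertible, and the Weitzenböck formula shows that $l+tc$ has only the trivial zero for $0\le t\le1$. Using this homotopy on a collar $A\times[0,1]$, we make $F$ a linear isomorphism over $A$. This trivialises $V|_A$, so the approximation descends to $B/A$:
$$f\colon S^{\xi^m\oplus V_{\mathbb H}}\to S^{\xi^m\oplus\mathbb H^n}.$$
Here $V_{\mathbb H}$ is a quaternionic bundle of rank $n$. The two copies of $\xi^m$ are identified by $l_0$, so $f$ is the identity on the $S^1$-fixed set. The class $[V_{\mathbb H}]-[\mathbb H^n]\in KSp(B,A)$ is the relative Dirac index.

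Stabilise so that $8\mid m$ and $n\ge2$ is even. Quaternionic bundles have canonical $KO_G$-Thom classes, because $\mathrm{Sp}(n)\times\mathrm{Sp}(1)$ lifts uniquely to $\mathrm{Spin}(4n)$. Use one fixed Thom class for $\xi^m$ on both sides. Then $f$ multiplies Thom classes by an element $\deg f\in KO_G(B/A)$. The use of such degrees goes back to Furuta [F].

**Proposition 1.** The relative Dirac index is zero, and
$$\deg f=1+(\xi-1)\,y(E)$$
for a natural class $y(E)\in KO(B,A)$. This class has rank zero and satisfies $\psi^3y(E)=y(E)$.

*Proof.* Restriction to the $S^1$-fixed set gives an equation of Euler classes,
$$e(\mathbb H^n)=\deg f\cdot e(V_{\mathbb H}).\tag{2}$$

The irreducible real representations of $G$ are $1$, $\xi$, and a representation $\rho_k$ with $S^1$-weights $\pm k$ for each $k\geq1$. The latter has real type for even $k$ and quaternionic type for odd $k$. Since $G$ acts trivially on the base, $KO_G$ splits by weight, with multiplicities in $KO$ or $KSp$ accordingly.

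The universal Euler class in $RO(\mathrm{Sp}(n)\times\mathrm{Sp}(1))$ has character $\prod_{i}(t+t^{-1}-x_i-x_i^{-1})$. Hence
$$e(V_{\mathbb H})=\rho_n-V_{\mathbb H}\otimes_{\mathbb H}\rho_{n-1}+\text{lower weights}.$$
If the top nonzero component of $\deg f$ had weight $k>0$, the right side of (2) would be nonzero in weight $n+k$. So $\deg f=d_0+d_1\xi$.

Since $\xi\rho_k=\rho_k$, weight $n$ of (2) gives $d_0+d_1=1$. Weight $n-1$ then gives $[V_{\mathbb H}]=[\mathbb H^n]$. Put $y=d_1$, which vanishes at the collapsed point $A$. Over any point, $e(\mathbb H^n)$ has nonzero character $(-2)^n$ at $j$, so (2) shows that $y$ has rank zero.

We may now stabilise so that $V=W$. The operation $\psi^3$ multiplies the Thom class by an element $\rho\in RO(G)$. Its character is $\prod(z+1+z^{-1})$, taken over pairs of eigenvalues $z^{\pm1}$. Naturality gives $\rho\,(\xi-1)(\psi^3y-y)=0$. The eigenvalues of $j$ are $\pm i$ and $-1$, so $\rho\,(\xi-1)=\rho(j)(\xi-1)=\pm(\xi-1)$. Thus $\psi^3y=y$. ∎

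Taking $A=B$ shows that the absolute class $y(E)\in KO(B)$ vanishes if $E$ has a fibrewise psc metric.

Given a map $K\to\mathcal R^+(M)$ from a finite complex, join its metrics linearly to $g$. This gives a family over $(K\times[0,1],K\times\{0,1\})$. We define $\nu\in KO^{-1}(K)$ to be its class $y$. Pointed spheres give the maps $\nu$ of the introduction.

**Proof of Theorem C.** The relative Dirac index of this family, in $KSp^{-1}(K)=KO^{-5}(K)$, is by definition the index difference. It vanishes by Proposition 1. For $x\in\pi_k\mathrm{Diff}_\partial(D^4)$, the $\alpha$-invariant of the Gromoll sphere is the index difference of $\mathrm{ev}_*x$ [H]. ∎

### Disc bundles

Let $X=B\mathrm{Diff}_\partial(D^4)$. A map $u\colon B\to X$ classifies a disc bundle $E_u$ with trivialised boundary. Let $M\#E_u$ be the result of replacing $B\times D^4\subset B\times M$ by $E_u$. The spin structure extends uniquely over it. Put $y(u)=y(S^4\#E_u)$.

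We have $\pi_1X=\pi_0\mathrm{Diff}^+(S^4)$. On this group, $y$ is a homomorphism
$$\delta\colon\pi_0\mathrm{Diff}^+(S^4)\to\widetilde{KO}(S^1)=\mathbb Z/2.$$
Reversing the orientation of the fibres gives $\bar y$ and $\bar\delta$. Thus $\bar\delta(h)=\delta(\bar h)$, where $\bar h$ is the conjugate of $h$ by a reflection.

### Involutions

Let $\tau$ be an orientation-preserving involution of a closed 4-manifold $Z$, acting trivially on $H^1(Z;\mathbb R)$ and $H^+(Z)$. Let $I$ be an antilinear involution covering $\tau$ on a spin$^c$ structure with $c_1^2=\mathrm{sign}(Z)$. If $Z$ is spin and $\tau$ has a spin lift $\tilde\tau$ of order four, we take $I=j\tilde\tau$. The lift has order four whenever $\tau$ fixes a surface.

With $I$ acting on forms by $-\tau^*$, the $I$-fixed part of the monopole map has index zero. The absolute value $d(Z,\tau)$ of its degree is Miyazawa's invariant. We use three known facts.

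* **(M1)** If $\tau$ preserves a psc metric, then $d=1$ [Mi, Ba].
* **(M2)** The invariant $d$ is multiplicative under equivariant connected sum at points of fixed surfaces [Mi, Ba].
* **(M3)** The double branched cover of the 2-twist spin of the pretzel knot $P(-2,3,7)$ has $d=3$. This is Miyazawa's formula for twist-roll spins together with his computation for this knot [Mi].

The next lemma is a $KO$-theoretic form of [KPT, Theorem 1.6].

**Lemma 2.** Let $\tau$ be an involution of $S^4$ fixing a 2-sphere. Then $\delta(\tau)=1$ if and only if $d(S^4,\tau)\equiv\pm3\pmod 8$.

*Proof.* An invariant metric gives an approximation $f\colon S^V\to S^W$ equivariant for $\Gamma=G\times\langle\tilde\tau\rangle$. The form parts of $V$ and $W$ are identified by $l_0$. The spinor parts are modules of equal dimension over $\mathbb H\otimes_{\mathbb R}\mathbb C$, hence isomorphic. So we may assume $V=W$. After stabilising, $f$ has a degree in $RO(\Gamma)$, whose character at $\gamma$ is $\deg f^\gamma$ by (1).

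If $\gamma$ fixes no nonzero spinor, this value is $1$. That covers a dense subset of $S^1\times\langle\tilde\tau\rangle$ and all of $jS^1\times\langle\tilde\tau^2\rangle$. The elements of $jS^1\times\{\tilde\tau^{\pm1}\}$ act as conjugates of $I$. Therefore
$$\deg f=1+n(\xi-1)(L-1),\qquad 1+4n=\pm d,\quad n\in\mathbb Z,$$
where $L$ is the sign representation of $\langle\tilde\tau\rangle$. On the mapping torus, for either spin lift, $L$ becomes the Möbius bundle. So $\delta(\tau)=n\bmod2$. ∎

## 3. Gluing

Boundary connected sum makes $X$ a connected algebra over the little 4-discs operad. Hence $X$ is weakly equivalent to a 4-fold loop space $\Omega^4T$ [Ma]. We write its sum as $+$.

**Proposition 3.**

1. For $u,u'\colon B\to X$ and $M$ spin with $b_2(M)=0$,
$$y(M\#E_u)=y(u),\qquad y(u+u')=y(u)+y(u')-2y(u)y(u').$$
2. Let $\tau$ be an involution of a homology 4-sphere $S$ with fixed set a 2-sphere. Let $N$ be obtained by equivariant surgery on that sphere, with the induced spin structure. Then $d(S,\tau)=d(N,\tau)$.

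The proof follows Bauer's exchange of necks [B]. For related formulas see [T] and [MPT, Proposition 7.3].

*Proof.* Take pieces $P,Q,D_1,D_2$ with a common psc boundary $Y$ and product collars, where $D_1$ and $D_2$ are psc. With $C=[-2\ell,2\ell]\times Y$, form
$$Z=(P\cup C\cup D_2)\sqcup(D_1\cup C\cup Q),\qquad Z'=(P\cup C\cup Q)\sqcup(D_1\cup C\cup D_2).$$

For (1), take $Y=S^3$, standard discs $D_i$, $Q=E_u$, and $P=E_{u'}$ or $B\times(M\setminus \mathring D^4)$. Choose $dw=\varepsilon\,dt$ on the necks, for a small $\varepsilon>0$. Support $\beta$ in the right-hand pieces. Define $\Pi$ by integration against closed 3-forms supported in $P$.

For (2), take $Y=S^1\times S^2$, let $P$ be the exterior of the fixed sphere, and take $D_2=D^2\times S^2$ and $D_1=Q=S^1\times D^3$. Put $w=0$ and restrict to $I$-fixed fields, so that $s$ and $\Pi$ disappear.

We show that $Z$ and $Z'$ have the same degree. This gives (1), because product bundles have degree $1$ and $(\xi-1)^2=-2(\xi-1)$. It gives (2) by (M1). All constants below are independent of $\ell$ and of the point of $B$.

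*Step 1: $l_0^{-1}$ is uniformly bounded.* In case (1), normalise $w$ on the right-hand piece. Then $e^w$ is bounded in $L^2$, and integrating against it bounds $|s|$ by a multiple of $\|l_0(a,s)\|$.

The translation-invariant operator on $\mathbb R\times Y$ is invertible. In case (2) this holds because $Y$ has no anti-invariant harmonic functions or 1-forms. In case (1), the operator is $\pm(\partial_t+\varepsilon)$ on forms $h(t)\,dt$. On their orthogonal complement it is a small perturbation of an invertible operator. Using a cutoff, we get
$$\|a\|_{L^2_1}\le \mathrm{const}\,\big(\|l_0(a,s)\|_{L^2}+\|a\|_{L^2(U)}\big),$$
where $U$ is a fixed neighbourhood of the pieces.

If the uniform bound failed, we would obtain in the limit a nonzero $L^2_1$ solution of $l_0(a,0)=0$ on one piece with a cylindrical end. Integration by parts gives $da=0$. The periods of $a$ vanish, because $\Pi a=0$ in case (1) and by anti-invariance in case (2). So $a=d\varphi$ with $\Delta\varphi=\langle dw,d\varphi\rangle$. By separation of variables, $\varphi$ tends to a constant along the end. The maximum principle gives $a=0$, a contradiction. Local elliptic estimates give the bounds in higher Sobolev norms.

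*Step 2: exchanging the necks.* On the two copies of $[-\ell,\ell]\times Y$, rotate pairs of fields by
$$(x_1,x_2)\mapsto(\cos\theta\,x_1+\sin\theta\,x_2,\ -\sin\theta\,x_1+\cos\theta\,x_2),$$
where $\theta$ runs from $0$ to $\pi/2$ with derivatives $O(1/\ell)$. This extends to an equivariant isomorphism $\mathcal U$ from fields on $Z$ to fields on $Z'$. It is $-1$ on $D_2$ and the identity on the other pieces. The variables $s$ move with the right-hand pieces.

Let $\chi$ equal $1$ on $P\cup Q$, decay to zero along the adjacent quarter of each neck with derivatives $O(1/\ell)$, and vanish elsewhere. Then
$$\mathcal U^{-1}(l'+\chi c')\,\mathcal U=l+\mathcal K+\chi c,$$
where $\mathcal K$ has order zero, is supported on the necks, and is $O(1/\ell)$ with all its derivatives.

*Step 3: an a priori bound.* Put $\chi_r=1-r+r\chi$. We claim there is a constant $R_0$ with the following property. For any $R$, once $\ell$ is large, every zero $x$ of
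$$l+\kappa\mathcal K+\chi_rc\qquad(\kappa,r\in[0,1])$$
with $\|x\|_{L^2_4}\le R$ satisfies $\|x\|_{L^2_4}\le R_0$.

Put $a'=\chi_ra$. The equations give
$$D_{a'}\Phi=e_1,\qquad d^+a'=\chi_r^2\,q(\Phi)+e_2,$$
where the $e_i$ are supported on the necks and are $O(R/\ell)$ in $L^2_4\subset C^1$. For large $\ell$, the term $e_2$ is as small as we like, and $e_3=D_{a'}^*e_1$ has norm at most $1$ in $L^2$ and in $L^\infty$.

Off $P\cup Q$ the scalar curvature is uniformly positive, and on $P\cup Q$ we have $\chi_r=1$. The Weitzenböck formula therefore gives
$$\tfrac12\Delta|\Phi|^2+c_0|\Phi|^2\le c_1\mathbf 1_{P\cup Q}+|e_3||\Phi|$$
for fixed $c_0,c_1>0$. The maximum principle and integration bound $\Phi$ in $L^\infty\cap L^2$.

Step 1 now bounds $s$, and bounds $a$ in $L^2_1\subset L^4$. The Dirac equation bounds $\Phi$ in $L^2_1\cap L^4_1$. So $c(x)$ is bounded in $L^2_1$, and $x$ in $L^2_2$. We then bound, in order, $a$ in $L^2_3$, $\Phi$ in $L^2_3$, and $x$ in $L^2_4$. Bounded geometry makes all constants uniform. This proves the claim. The same proof works on $Z'$ with $\mathcal K=0$. For $\kappa=r=0$ there are no error terms, so the bound holds for all zeros.

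*Conclusion.* Take $R=10R_0$, and take $\ell$ so large that also $\|\mathcal U^{\pm1}\|\le2$. The homotopies of Step 3 have no zeros with norm in $(R_0,R]$. Together with $\mathcal U$, they identify the stable classes of $Z$ and $Z'$. On the subspace $\Phi=0$ they run through linear isomorphisms, so they respect our Thom classes. ∎

Clutching and Proposition 3 give, for $x\in\pi_{k+1}X=\pi_k\mathrm{Diff}_\partial(D^4)$,
$$\nu(\mathrm{ev}_*x)=\pm y(x)\in\widetilde{KO}(S^{k+1}).\tag{3}$$

## 4. A chiral diffeomorphism of $S^4$

**Proposition 4.** The standard $S^4$ has an involution $\tau$ fixing a 2-sphere such that $d(S^4,\tau)=3$ and $\tau$ is isotopic to the square of an orientation-reversing diffeomorphism.

An involution with $d=3$ was first found in [KPT], using Cappell–Shaneson spheres. The new point is the orientation-reversing square root.

*Proof.* Let $K$ be the figure-eight knot, the closure of the braid $(\sigma_1\sigma_2^{-1})^2$. Shift the braid by one letter and reflect the disc, which exchanges $\sigma_1$ and $\sigma_2^{-1}$. This gives an orientation-reversing symmetry $r_0$ of $(S^3,K)$ of order four, acting freely on $K$. Its square $\rho$ is the rotation by $\pi$ about the braid axis.

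The normal bundle of $K/\langle r_0\rangle$ has a nowhere zero section, so $K$ has an invariant longitude. This is the Seifert longitude, because $r_0$ reverses linking numbers. Hence the boundary of the exterior $E_K$ has longitude and meridian coordinates $(l,m)\in(\mathbb R/\mathbb Z)^2$ in which $r_0(l,m)=(l+\frac14,-m)$. On $S^1\times E_K$ put
$$r(t,x)=(t+\tfrac14,\,r_0x),\qquad \tau=r^2.$$

We close up $S^1\times E_K$ using Montesinos twins, as in [Pl]. Denote the classes of the coordinate circles of the boundary 3-torus by $t,\lambda,\mu$, and put $e=t+\lambda$. The 2-torus $\mathbb T$ generated by $e$ and $\mu$ acts on the boundary, with orbit map $u=l-t\in\mathbb R/\mathbb Z$. For a basis $a,b$ of $\langle e,\mu\rangle$, define two closed manifolds:

* $N(a)$ is obtained by collapsing all the $a$-circles in the boundary.
* $S(a,b)$ is obtained by collapsing the $a$-circles over one closed arc of the $u$-circle, and the $b$-circles over the complementary closed arc.

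Both have their standard toric smooth structures. The two arcs give 2-spheres $K_a,K_b\subset S(a,b)$.

A neighbourhood of the second arc corresponds to $S^1\times D^3$ in $N(a)$ and to $D^2\times S^2$ in $S(a,b)$. So $S(a,b)$ is surgery on $N(a)$ along a circular $\mathbb T$-orbit, framed by the $b$-action, with belt sphere $K_b$. The same holds with $a$ and $b$ exchanged. Replacing $b$ by $a+b$ changes the framing by one twist, so $S(a,a+b)$ is the Gluck twist of $S(a,b)$ along $K_b$.

Set $S=S(e,e+\mu)$.

*$S$ is the standard sphere.* We have $N(\mu)=S^1\times S^3$, with collapsed torus $S^1\times K$. The pair $(S(e,\mu),K_\mu)$ is obtained from this pair by surgery along the curve $t+\lambda$. That is Litherland's roll spin of $K$ in $S^4$. So $S$ is the Gluck twist of a roll spin of $K$. Naylor and Schwartz [NS] prove that the Gluck twist of any twist-roll spin of a knot with unknotting number one is standard. Hence $S\cong S^4$.

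*The degree is three.* On the boundary 3-torus, $\tau$ is the translation by $e/2\in\mathbb T$. So it extends to an involution of $S$ with fixed set $K_e$. Surgery on $K_e$ gives $N(e+\mu)$.

By averaging, choose a $\rho$-invariant map $\varphi\colon E_K\to\mathbb R/\mathbb Z$ equal to $m$ on the boundary. The diffeomorphism $(t,x)\mapsto(t-\varphi(x),x)$ commutes with $\tau$ and takes $e+\mu$ to $\lambda+\mu$. Thus
$$(N(e+\mu),\tau)\cong\big(S^1\times Y,\ (t+\tfrac12,\rho)\big),\qquad Y=S^3_1(K).\tag{4}$$

The quotient by $\rho$ of $K$ together with its axis is the closure of $\sigma_1\sigma_2^{-1}$ together with its axis. This is the two-bridge link $6^2_2$, whose unknotted components can be interchanged. The slope $1$ descends to the slope $1/2$. Hence $Y/\rho=S^3$, and the branch set is, up to mirror image, the closure of
$$\sigma_1\sigma_2^{-1}(\sigma_2\sigma_1)^6=\sigma_1^2(\sigma_2\sigma_1)^5.$$
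This is $P(-2,3,7)$.

By Zeeman's theorem [Z], surgery on the 2-twist spin of $P(-2,3,7)$ gives the mapping torus of $\rho\colon Y\to Y$. Its double cover is again (4). Exactly one of the two spin structures on $S^1\times Y$ gives the involution a lift of order four. Orientations do not matter, since $t\mapsto-t$ commutes with the involution. Two applications of Proposition 3(2), with (M3), give $d(S,\tau)=3$.

*The square root.* The manifold $N(e)$ is $S^1\times E_K$ together with a copy of $D^2\times T^2$, with coordinates $(z,u,m)$ and $\arg z=2\pi t$. The map $r$ extends over it by $(z,u,m)\mapsto(iz,u,-m)$.

We obtain $S$ by surgery on the circle $z=u=0$, with normal coordinates $v=(ze^{-2\pi im},u)\in\mathbb C\oplus\mathbb R$. Write $R_\theta$ for rotation of the factor $\mathbb C$. In these coordinates
$$r(m,v)=(-m,\ R_{\pi/2}R_{4\pi m}v).$$
The loop $m\mapsto R_{4\pi m}$ extends to a map $H\colon D^2\to SO(3)$. Extend $r$ over $D^2\times S^2$ by
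$$(\zeta,v)\mapsto(\bar\zeta,\ R_{\pi/2}H(\zeta)v).$$
This is an orientation-reversing diffeomorphism of $S$.

Its square equals $\tau$ outside $D^2\times S^2$. Inside, it has the form $(\zeta,v)\mapsto(\zeta,H'(\zeta)v)$ with $H'=R_\pi$ on $\partial D^2$, while $\tau$ corresponds to the constant map $R_\pi$. Since $\pi_2SO(3)=0$, the maps $r^2$ and $\tau$ are isotopic. ∎

**Proof of Theorem B, except the last assertion.** Let $h$ be $r$ followed by a reflection. Then $h$ preserves orientation and $\bar hh=r^2$. By Lemma 2,
$$\delta(h)+\bar\delta(h)=\delta(\tau)=1.$$
So $(\delta,\bar\delta)$ takes $h$ and $\bar h$ to the standard basis of $(\mathbb Z/2)^2$, in some order. Conjugation by the reflection exchanges the two coordinates. Hence $\pi_0\mathrm{Diff}(S^4)=\pi_0\mathrm{Diff}^+(S^4)\rtimes\mathbb Z/2$ surjects onto $(\mathbb Z/2)^2\rtimes\mathbb Z/2$, which is dihedral of order eight.

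By (3), applied to both orientations of $M$, the orbit of $g$ meets at least four components of $\mathcal R^+(M)$. ∎

Let $g_0$ be the round metric. The connected sum of $h^*g_0$ with its mirror image is psc-isotopic to $(\bar hh)^*g_0$. Since $\delta(\bar hh)=1$, it is not psc-isotopic to $g_0$. So the mirror image is not an inverse in Walsh's monoid.

## 5. Periodic families

As in [CSS], we propagate one class of order two by Toda brackets. The brackets we need exist only in the fourfold delooping $T$ of $X$, whereas Proposition 3 controls only one loop coordinate. Lemmas 5 and 6 bridge this gap.

Let $P^n=S^{n-1}\cup_2e^n$, and let $i$ be the inclusion of the bottom cell. We use the following standard facts.

* **(K)** For $n\equiv2,3,4\pmod8$, the group $\widetilde{KO}(P^n)$ is $\mathbb Z/4$, $\mathbb Z/2$, $\mathbb Z/2$ respectively. Multiplication by $\eta$ takes a generator of each of the first two to a generator of the next. In the first two cases, the generators are exactly the classes that are nonzero on the bottom cell.
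* **(T1)** The 2-primary parts of $\pi_{12}S^5$ and $\pi_{13}S^5$ inject into the stable stems. The first is $\mathbb Z/2$, generated by a class $\sigma'''$ which is stably $8\sigma$ at the prime 2 [To].
* **(T2)** We have $\pi_{12}S^3=(\mathbb Z/2)^2$. The group $\pi_{14}S^5=(\mathbb Z/2)^3$ is generated by the double suspension of $\pi_{12}S^3$ and the composite $\nu_5\nu_8\nu_{11}$ of suspended Hopf maps [To].
* **(A)** Every element of the stable bracket $\langle\eta,2,8\sigma\rangle$ has nonzero image in $KO_9$ [A, §12].

For $\alpha\in\pi_1X=\pi_5T$ and $\theta\colon\Sigma^4B\to S^5$, let $\alpha*\theta\colon B\to X$ be the adjoint of $\alpha\circ\theta$. As a stable map, $\theta$ induces $\theta^*\colon\widetilde{KO}(S^1)\to\widetilde{KO}(B)$. Consider the formula
$$y(\alpha*\theta)=\theta^*y(\alpha).\tag{5}$$

**Lemma 5.** Formula (5) holds if $\theta$ is the triple suspension of a map $\Sigma B\to S^2$.

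*Proof.* In this case $\alpha*\theta$ factors through the $H$-map $\Omega S^2\to X$ extending $\alpha$. Since $2y(\alpha)=0$, Proposition 3 shows that the pullback of $y$ along the product map $(S^1)^n\to\Omega S^2$ is $\sum_k\mathrm{pr}_k^*\,y(\alpha)$.

Let $y'\in\widetilde{KO}(\Omega S^2)$ be obtained from $y(\alpha)\in\widetilde{KO}{}^1(S^2)$ by the evaluation $\Sigma\Omega S^2\to S^2$. This class is primitive, so it has the same pullback. By the James splitting, the $KO$-theory of the $n$th James stage of $\Omega S^2$ injects into that of $(S^1)^n$. So $y=y'$ on every finite stage. The pullback of $y'$ to $B$ is $\theta^*y(\alpha)$. ∎

**Lemma 6.** Formula (5) holds for every $\theta\in\pi_{14}S^5$.

*Proof.* Both sides are additive in $\theta$. Both vanish for $\nu_5\nu_8\nu_{11}$, since they factor through $\widetilde{KO}(S^7)=0$. By (T2) it remains to treat $\theta=\Sigma^2\phi$ with $\phi\in\pi_{12}S^3$.

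Extend $\phi$ to $\bar\phi\colon P^{13}\to S^3$, and let $\eta_2\colon S^3\to S^2$ be the Hopf map. Factoring $\eta_2\wedge\bar\phi$ in its two ways gives
$$\Sigma^2\bar\phi\circ\Sigma^4(\eta\wedge1)\simeq\Sigma^3(\eta_2\circ\bar\phi),$$
where $\eta\wedge1\colon P^{12}\to P^{11}$. Signs are irrelevant, because the suspended Hopf map has order two.

Lemma 5 applies to the right side. So the two sides of (5) for $\Sigma^2\bar\phi$, which lie in $\widetilde{KO}(P^{11})$, agree after applying $(\eta\wedge1)^*$. That map is injective by (K), so they agree. Now restrict to the bottom cell. ∎

**Lemma 7.** There is a map $v\colon P^{14}\to P^6$ with $v\,i\,\eta\simeq i\,\theta_0$ for some $\theta_0\in\pi_{14}S^5$. As a stable map, $v$ induces isomorphisms $\widetilde{KO}(P^n)\to\widetilde{KO}(P^{n+8})$ for $n\equiv2,3\pmod 8$. Moreover, $\theta_0^*\colon\widetilde{KO}(S^1)\to\widetilde{KO}(S^{10})$ is nonzero.

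*Proof.* By (T1), the composites $2\iota\circ\sigma'''$, $\sigma'''\circ2\iota$ and $\sigma'''\circ\eta$ vanish. Let $\tilde\sigma\colon S^{13}\to P^6$ be a coextension of $\sigma'''$. By [To, Proposition 1.8], we have $\tilde\sigma\eta=i\theta_0$ for some $\theta_0$, and $2\tilde\sigma=i\theta_1$ with $\pm\theta_1\in\{2\iota,\sigma''',2\iota\}$.

The stable bracket $\langle2,8\sigma,2\rangle=8\sigma\eta+2\pi_8^s$ is zero. So $\theta_1=0$ by (T1), and $\tilde\sigma$ extends to a map $v$.

Up to Bott periodicity, a generator of $\widetilde{KO}(P^{8k+2})$ is the image of a stable extension $\bar\eta$ of $\eta$. The composite $\bar\eta\tilde\sigma$ lies in $\langle\eta,2,8\sigma\rangle$. By (A) and (K), $v^*$ takes a generator to a generator. Multiplying by $\eta$ gives the case $n\equiv3$. It also gives the claim about $\theta_0$, since $\eta\colon KO_9\to KO_{10}$ is injective. ∎

**Proposition 8.** For every $k\ge0$ there is a map $u_k\colon P^{8k+2}\to X$ such that $y(u_k)$ generates $\widetilde{KO}(P^{8k+2})$.

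*Proof.* Let $\alpha\in\pi_1X$ be the class of the involution $\tau$ of Proposition 4. The involution of [KPT] would serve equally well. Then $2\alpha=0$, and $y(\alpha)\ne0$ by Lemma 2. Let $u_0$ be an extension of $\alpha$ over $P^2$.

Let $u_1\colon P^{10}\to X$ be the adjoint of $P^{14}\xrightarrow{v}P^6\to T$, where the second map is adjoint to $u_0$. By Lemmas 6 and 7,
$$\eta\cdot y(u_1i)=y(u_1i\eta)=y(\alpha*\theta_0)=\theta_0^*\,y(\alpha)\ne0.$$
So $y(u_1)$ is nonzero on the bottom cell, and hence is a generator. For $k\ge1$ put $u_{k+1}=u_k\circ\Sigma^{8k-4}v$ and apply Lemma 7. ∎

**Proof of Theorem A.** Put $x_k=u_ki\in\pi_{8k+1}X$. Define $x_k'\in\pi_{8k+2}X$ by $x'_k=x_k\eta$ for $k\ge1$, and $x_0'=\alpha*\Sigma^3\eta_2$. All these elements have order two and nonzero $y$; for $x'_0$ this uses Lemma 5. With (3), this gives the split surjections.

In the other degrees $KO_{k+1}$ is $0$ or $\mathbb Z$. The operation $\psi^3$ acts on $\widetilde{KO}(S^{4n})=\mathbb Z$ by $9^n$, so $\nu=0$ by Proposition 1. This proves (1).

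For (2), let $x\in\pi_nX$ and $\phi\colon S^m\to S^n$, and suppose $\mathrm{ev}_*(x\phi)=0$. Then $M\#E_{x\phi}$ has a fibrewise psc metric. Apply Proposition 1 over the mapping cylinder of $\phi$, relative to $S^m$. It shows that $y(x)$ extends to a $\psi^3$-invariant class on the mapping cone $C_\phi$. We rule this out in two cases.

*Case $x=x_k'$, $\phi=\eta$.* Here $\widetilde{KO}(C_\phi)=\widetilde{KO}(\Sigma^{8k}\mathbb{CP}^2)=\mathbb Z$, and $\psi^3$ acts by $3^{4k+2}$. Only zero is invariant.

*Case $x=x_k$, $\phi=\sigma$, $k\ge1$.* Here $C_\phi=\Sigma C$ with $C=S^{8k}\cup_\sigma e^{8k+8}$. The group $\widetilde{KO}(C)$ is free on classes $b_0,b_1$ belonging to the bottom and top cells. Since $\sigma$ has $e$-invariant $\pm1/240$ [A],
$$\psi^3b_0=3^{4k}b_0+Nb_1,\qquad N\in3^{4k}(3^4-1)\big(\pm\tfrac1{240}+\mathbb Z\big).$$
So $N$ is odd. The group $\widetilde{KO}(\Sigma C)=(\mathbb Z/2)^2$ has basis $\eta b_0,\eta b_1$. Neither extension of $y(x_k)$, namely $\eta b_0$ or $\eta b_0+\eta b_1$, is invariant.

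Hence $\mathrm{ev}_*$ is nonzero in degrees $8k+2$ for $k\geq0$, and in degrees $8k+7$ for $k\ge1$. ∎

**End of the proof of Theorem B.** Lemmas 5 and 6 apply equally to $\bar y$. For any $\alpha\in\pi_1X$, the elements $\alpha*\Sigma^3\eta_2\in\pi_2X$ and $\alpha*\theta_0\in\pi_{10}X$ are killed by two. Both have $(y,\bar y)=(\delta(\alpha),\bar\delta(\alpha))$.

Extend $\alpha*\theta_0$ over $P^{11}$, compose with suspensions of $v$, and restrict to the bottom cell. By Lemma 7, this gives an element of each $\pi_{8k+2}X$, $k\ge1$, which is killed by two and has the same pair of invariants. Taking $\alpha=h$ and $\alpha=\bar h$, and using (3) for both orientations, gives the summand $(\mathbb Z/2)^2$. ∎

## 6. Proof of Theorem D

After choosing the orientation, we may write $M=\#^p(S^2\times S^2)\,\#^q\,\overline{\mathbb{CP}}{}^2$ with $p,q\geq0$. Give each $S^2\times S^2$ the rotation by $\pi$ of one factor, and each $\overline{\mathbb{CP}}{}^2$ complex conjugation. Connected sums at fixed points give an involution $\iota$ of $M$. By the Gromov–Lawson construction, it preserves a psc metric $g$.

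This involution acts trivially on $H^+(M)$. It has an antilinear lift $I$ to the spin$^c$ structure whose $c_1$ is the sum of the $q$ exceptional classes. Put
$$(M,\iota_n)=(M,\iota)\,\#\,2^n(S^4,\tau).$$
By (M1) and (M2), $d(M,\iota_n)=3^{2^n}$. For an involution of $M$, call $S^N\times_{\mathbb Z/2}M\to\mathbb{RP}^N$ its Borel bundle.

**Lemma 9.** For each $n$ there is an $N$ such that the Borel bundle of $\iota_n$ over $\mathbb{RP}^N$ has no fibrewise psc metric.

*Proof.* Use a reference spin$^c$ connection with harmonic curvature $\omega$, so that the curvature equation is $d^+a+\omega^+=q(\Phi)$. Any fibrewise metric on the Borel bundle gives a family of monopole maps over $S^N$. Using $I$, it descends to a nonequivariant family over $\mathbb{RP}^N$. If $f\colon S^V\to S^W$ approximates this family, let $\kappa\in K(\mathbb{RP}^N)$ be the degree of
$$f\wedge f\colon S^{V\otimes\mathbb C}\to S^{W\otimes\mathbb C}.$$
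It is independent of the metric.

For an invariant metric, $\kappa$ is the image of an element $\hat\kappa\in R(\mathbb Z/2)$. The Dirac index is zero and $I=-1$ on $H^+$, so $W-V=pL$, where $L$ is the sign representation. By (1), $\hat\kappa(I)=2^p\,d(M,\iota_n)^2$.

Now suppose the metric is fibrewise psc. Scale first $q(\Phi)$ and then $ia\cdot\Phi$ to zero. By the Weitzenböck formula and Hodge theory, the only zeros throughout are $\Phi=0$, $a=0$, over the locus $\Omega$ where $\omega^+=0$.

We end with the affine map $l+\omega^+$. Near $\Omega$ the Dirac operator is invertible, so $l$ is injective with cokernel $H^+\cong pL$. The term $\omega^+$ is a section of $H^+$ vanishing exactly on $\Omega$. Since Thom classes can be supported near zero, $\kappa$ is the Euler class of $H^+\otimes\mathbb C$, which is $(1-L)^p$.

The map $R(\mathbb Z/2)\to\varprojlim K(\mathbb{RP}^N)$ is injective. If fibrewise psc metrics existed for all $N$, we would get $\hat\kappa=(1-L)^p$. This gives $d(M,\iota_n)=1$, a contradiction. ∎

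**Lemma 10.** The Borel bundles of $\iota_n$ and $\iota$ are isomorphic over $\mathbb{RP}^n$.

*Proof.* Remove an invariant disc about a fixed point of $\tau$. What remains is an involution of $D^4$ equal to $R=\mathrm{diag}(1,1,-1,-1)$ near the boundary. Its Borel bundle is classified by a section $s$ of
$$S^\infty\times_{\mathbb Z/2}X\to\mathbb{RP}^\infty,$$
where $\mathbb Z/2$ acts on $X$ by conjugation with $R$. The zero section corresponds to the linear action. Boundary connected sum along the fixed plane adds sections. The local systems $\pi_kX$ are trivial, because $R$ lies in a circle group acting on $X$.

If a section is null over $\mathbb{RP}^{k-1}$, the obstruction to making it null over $\mathbb{RP}^k$ lies in $H^k(\mathbb{RP}^\infty;\pi_kX)$. This obstruction is additive, and the group is killed by two. By induction, $2^ns$ is null over $\mathbb{RP}^n$. The Borel bundle of $\iota_n$ is obtained from that of $\iota$ by replacing a linear disc bundle with the one classified by $2^ns$. ∎

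Suppose that $\pi_k(\mathcal R^+(M),g)=0$ for all $k\ge n$, for some $n\ge2$. By Lemma 10, the metric $g$ gives a fibrewise psc metric on the Borel bundle of $\iota_n$ over $\mathbb{RP}^n$. By obstruction theory it extends over every $\mathbb{RP}^N$. This contradicts Lemma 9 and proves Theorem D. ∎
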